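\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[hmargin=3.0cm,vmargin=3.0cm]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\theoremstyle{remark}
\newtheorem{Rem}[Def]{Remark}
\theoremstyle{plain}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{MThm}{Theorem}

\newcommand{\dfn}{\doteq}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cinfty}{\mathscr{C}^\infty}
\newcommand{\MM}{\mathscr{M}}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\LLambda}{\underline{\Lambda}}
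\newcommand{\gr}{\mathfrak}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\re}{Re}

\keywords{Global solvability, invariant operators, homogeneous flows, semisimple Lie groups}
\subjclass[2020]{35F35 (primary), 37A17, 22E46, 58J10 (secondary)}

\title[Real involutive systems on compact quotients]{Real involutive systems on compact quotients of semisimple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  On the quotient of a linear semisimple Lie group without compact factors by an irreducible cocompact lattice, we determine all the essentially real, left-invariant involutive structures that are globally solvable in degree one. Unless the structure is tangent to a compact subgroup, solvability can only fail in the presence of a Hermitian factor. It is then governed by a one-sided Diophantine condition on the weights of holomorphic automorphic forms. In rank one this classifies the stable homogeneous flows, and tells exactly on which of these spaces Katok's stability conjecture holds for ergodic flows. The main tool is an estimate for the twisted cohomological equation of a unipotent flow that is uniform in the twist.
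\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be a compact manifold. An involutive subbundle $\VV \subset \C T \Omega$ determines a complex of first-order operators
\[
  \dd' : \cinfty(\Omega; \LLambda^{q-1}) \longrightarrow \cinfty(\Omega; \LLambda^{q}),
\]
and $\VV$ is called \emph{globally solvable in degree $q$} if this map has closed range (see~\cite{bch} for the construction). When $\VV$ is essentially real, that is, the complexified tangent bundle of a foliation, $\dd'$ is the exterior derivative along the leaves. Solvability in degree one then says that the system $\dd' u = f$ has a smooth solution whenever $f$ satisfies the compatibility conditions.

Ara\'ujo, Ferra, Jahnke and Ragognette~\cite{afjr} studied this problem for left-invariant structures on a compact Lie group, and showed that there the first degree controls the whole complex. A left-invariant structure on a non-compact group descends to its compact quotients, where the same problem can be posed. The vector fields no longer commute with a Laplacian, and the question is substantial already for a single vector field. Our aim is to answer it in degree one, for structures of any rank, when the group is semisimple.

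\subsection*{Left-invariant structures on compact quotients}

Throughout, $G$ is a connected, linear, semisimple Lie group without compact factors, $\Gamma \subset G$ is an irreducible cocompact lattice, and $\Omega \dfn \Gamma \backslash G$. Essentially real, left-invariant structures $\VV$ correspond to subalgebras $\gr{h}$ of the Lie algebra $\gr{g}$.

We call $\gr{h}$ \emph{bounded} if it lies in the Lie algebra of a compact subgroup. We call it \emph{almost bounded} if
\[
  \gr{h} = \gr{h}_0 \oplus \R (E + A),
\]
where $\gr{h}_0$ is a bounded subalgebra, $E \neq 0$ is nilpotent, $A$ is elliptic (i.e., $\R A$ is bounded), and $E, A$ commute with each other and with $\gr{h}_0$. In that case we complete $E$ to an $\gr{sl}_2$-triple $(E, H, F)$ in the centralizer of $\gr{h}_0 + \R A$, and set $W \dfn E - F$. By~\cite{mostow} there is a Cartan decomposition $\gr{g} = \gr{k} \oplus \gr{p}$ with $H, E + F \in \gr{p}$ and $\gr{h}_0 + \R A + \R W \subset \gr{k}$. For bounded $\gr{h}$ we use the same notation with $\gr{h}_0 = \gr{h}$ and $E = A = W = 0$.

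Let $K \subset G$ be the subgroup with Lie algebra $\gr{k}$, and $T$ a maximal torus of the centralizer of $\gr{h}_0 + \R A + \R W$ in $K$. Let $\langle \cdot, \cdot \rangle$ be minus the Killing form on $\gr{k}$. We identify the character $\exp Y \mapsto e^{i \langle \eta, Y \rangle}$ of $T$ with $\eta$, so that the characters form a lattice $\widehat{T} \subset \gr{t}$. We write $|\eta|_{\gr{h}_0}$ for the length of the orthogonal projection of $\eta$ onto $\gr{h}_0$.

Finally, let $\gr{g}_E$ be the ideal generated by $E$. We say that $E \neq 0$ is \emph{holomorphic} if the symmetric space of $\gr{g}_E$ has an invariant complex structure such that $-i \ad W \geq 0$ on the holomorphic tangent space $\gr{p}^+$. This complex structure is unique, and geometrically the condition says that the hyperbolic plane determined by the triple is a complex curve. An element $\eta \in \gr{k}$ is then \emph{positive} if $-i \ad \eta > 0$ on $\gr{p}^+$. Our main result is the following.

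\begin{MThm}
  \label{main1}
  The structure defined by $\gr{h}$ fails to be globally solvable in degree one if and only if one of the following holds.
  \begin{enumerate}
  \item[(a)] $\gr{h}$ is bounded, and there is a sequence $\eta_n \in \widehat{T}$ such that
    \[
      0 < |\eta_n|_{\gr{h}} \leq (2 + |\eta_n|)^{-n}.
    \]
  \item[(b)] $\gr{h}$ is almost bounded, $E$ is holomorphic, and there is a sequence of positive $\eta_n \in \widehat{T}$, with $\langle \eta_n, W \rangle$ bounded, such that
    \begin{equation}
      \label{eq:liouville}
      0 < \langle \eta_n, A \rangle \leq (2 + |\eta_n|)^{-n},
      \qquad
      |\eta_n|_{\gr{h}_0} \leq \langle \eta_n, A \rangle^n.
    \end{equation}
  \end{enumerate}
\end{MThm}

Condition (a) is the Liouville condition known from tori~\cite{gw}, and the bounded case is treated as on a compact group. The content of the theorem lies in the unbounded case. To see what (b) means, consider
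\begin{equation}
  \label{eq:example}
  X =
  \begin{pmatrix} 0 & 1 \\ 0 & 0 \end{pmatrix} \oplus
  \begin{pmatrix} 0 & 1 \\ -1 & 0 \end{pmatrix} \oplus
  \begin{pmatrix} 0 & a \\ -a & 0 \end{pmatrix},
  \quad a \in \R,
\end{equation}
as a vector field on quotients of $\SL_2(\R)^3 \subset \mathrm{Sp}_6(\R) \subset \SL_6(\R)$. For the first group, $X$ has closed range unless $a$ is a Liouville number. For the second, it has closed range unless $0 < p + aq \leq (p + q)^{-n}$ can be solved in \emph{positive} integers for every $n$; in particular it does for all $a \geq 0$. For the third, it always has closed range.

\subsection*{Homogeneous flows}

In dynamics, a flow whose generator has closed range on $\cinfty(\Omega)$ is called \emph{stable}. Katok conjectured that a homogeneous flow on a compact homogeneous space can only fail to be stable by projecting onto a Liouville linear flow on a torus; see~\cite[Section~7]{ffr}. On our spaces the flow of $X \in \gr{g}$ is ergodic exactly when $X$ is not elliptic, and it is then mixing~\cite{moore}. So the conjecture predicts that all ergodic homogeneous flows on $\Omega$ are stable. Theorem~\ref{main1} lists the unstable flows, and yields:

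\begin{MThm}
  \label{main2}
  The following are equivalent:
  \begin{enumerate}
  \item every subalgebra $\gr{h}$ that is not bounded defines a structure globally solvable in degree one;
  \item every ergodic homogeneous flow on $\Omega$ is stable;
  \item $G$ has no Hermitian simple factor, or $\rank K \leq 2$.
  \end{enumerate}
\end{MThm}

Stability is known for accessible partially hyperbolic systems~\cite{kk, wilkinson}, for horocycle flows~\cite{ff03}, for unipotent flows on quotients of simple groups~\cite{ramirez} (see also~\cite{wang}), and for Diophantine nilflows~\cite{ff07}. Proposition~\ref{prop:known} recovers what we need from these works. The remaining generators on $\Omega$ have the form $E + A$. On an eigenspace of $A$ they act as $E + i \lambda$, where $\lambda \in \R$ may be extremely small.

This twisted operator was studied by Flaminio, Forni and Tanis~\cite{fft} for $\SL_2(\R)$, and by Tanis and Wang~\cite{tw} for some groups of higher rank. The estimates of~\cite{fft} lose a power of $1/|\lambda|$ that grows with the order of the Sobolev norm, so estimates of that kind do not reach Liouville $A$. We determine when there is no loss. Below, $\| \cdot \|_s$ are the Sobolev norms and $\cinfty_0(\Omega)$ is the space of smooth functions of mean zero.

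\begin{MThm}
  \label{main3}
  A nilpotent $E \neq 0$ is not holomorphic if and only if for every $s$ there are $s'$ and $C$ such that
  \[
    \| u \|_s \leq C \| (E + i \lambda) u \|_{s'},
    \quad \forall u \in \cinfty_0(\Omega), \ \forall \lambda \in \R.
  \]
\end{MThm}

The proof is a blow-up argument. In Section~\ref{sec:estimates} we bound, uniformly in $\lambda$, all derivatives of $u$ of sufficiently positive $H$-weight. If the full estimate fails along a sequence, we rescale by the flow of $H$ so that $\lambda = 1$, a device also used in~\cite{fft}. In Section~\ref{sec:rescaling} we extract from the rescaled sequence an eigenvector of the Casimir operator of the triple. It lives in a unitary $\gr{g}$-module over a non-Archimedean field, introduced in Section~\ref{sec:module}, where we show that such an eigenvector forces a lowest weight structure. This last step is close in spirit to the theory of discretely decomposable restrictions~\cite{kobayashi}. Sections~\ref{sec:solvable} and~\ref{sec:nonsolvable} prove the two directions of the main theorems.

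We do not classify solvability in higher degrees. In contrast with~\cite[Theorem~1]{afjr}, it does not follow from solvability in degree one (Remark~\ref{rem:degree2}).

\section{Preliminaries}

We denote by $(\cdot, \cdot)$ and $\| \cdot \|$ the inner product and norm of $L^2(\Omega)$. The subspace $L^2_0(\Omega)$ of functions of mean zero is a Hilbert sum of irreducible representations of $G$. We write $e^Y$ for the right translation by $\exp Y$, $U$ for the complexified enveloping algebra of $\gr{g}$, $\ZZ$ for its center, and $Q^*$ for the formal adjoint of $Q \in U$.

Let $\Delta \geq 0$ be the Laplacian of the left-invariant metric given by a Cartan involution, and $\| u \|_s \dfn \| (1 + \Delta)^{s/2} u \|$. These norms are log-convex in $s$, and another involution gives equivalent norms. Decompositions into irreducible subspaces for $G$, or into isotypic subspaces for a closed subgroup of $K$, are orthogonal for all of them.

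An operator $P$ is \emph{bounded below} on a space of smooth functions if for each $s$ there are $s', C$ with $\| u \|_s \leq C \| P u \|_{s'}$ on that space. The kernel of $\dd'$ on $\cinfty(\Omega)$ consists of the invariants of a compact group if $\gr{h}$ is bounded, and of the constants otherwise~\cite{moore}. By the Open Mapping Theorem, $\dd'$ has closed range if and only if it is bounded below on the smooth functions orthogonal to this kernel.

\subsection{Triples}

Let $[H, E] = 2E$, $[H, F] = -2F$, $[E, F] = H$ in $\gr{g}$, with $E \neq 0$, and let $\gr{s}$ be their span. As $G$ is linear, $\gr{s}$ integrates to a homomorphism $\SL_2(\R) \to G$. The space $\Omega$ has a strong spectral gap (see the introduction of~\cite{ks}), so this copy of $\SL_2(\R)$ has no almost invariant vectors in $L^2_0(\Omega)$. Hence
\begin{equation}
  \label{eq:gap}
  \| u \| \leq C ( \| E u \| + \| F u \| ), \quad \forall u \in \cinfty_0(\Omega).
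\end{equation}

Set $h \dfn -i W$ and $e_\pm \dfn \frac{1}{2} (H \pm i (E + F))$. Then $(e_+, h, e_-)$ is a triple with $h^* = h$ and $e_+^* = - e_-$. The Casimir element of $\gr{s}$ is
\begin{equation}
  \label{eq:casimir}
  \Box \dfn (H + 1)^2 + 4 F E = (H - 1)^2 + 4 E F = (h - 1)^2 + 4 e_+ e_-.
\end{equation}
A function has \emph{parity} $p \in \{0, 1\}$ if $e^{\pi W}$ multiplies it by $(-1)^p$. By Bargmann's classification, on functions of parity $p$ we have
\begin{equation}
  \label{eq:spectrum}
  \operatorname{spec} \Box \subset (-\infty, 1 - p] \cup \{ k^2 \ ; \ k \in \Z, \ k \equiv p + 1 \bmod 2 \}.
\end{equation}

The operator $D \dfn iF$ is self-adjoint, and $e^{tH} D e^{-tH} = e^{-2t} D$. So, if $\varphi(D)$ is $|D|^j$ or $D_\pm^j$, where $D_\pm \dfn \max \{ \pm D, 0 \}$ and $j > 0$, then on smooth functions
\begin{equation}
  \label{eq:homog}
  \varphi(D) H = (H + 2j) \varphi(D).
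\end{equation}

Let $\gr{g}_w$ and $U_w$ be the eigenspaces of $\ad H$ with eigenvalue $w \in \Z$, and $U_{\geq w}$, $U_{\leq w}$ the corresponding sums. Notice that $U_w^* = U_w$. The next two lemmas are algebraic, and are proved in Appendix~\ref{ap}. The second is a variant of the Casselman--Osborne lemma~\cite{co}.

\begin{Lem}
  \label{lem:transversal}
  For $Q \in U_w$ there are finitely many $P_r, P_r' \in U_{-r}$ and $R_r, R_r' \in U_{r}$, with $r \geq 0$, such that for all $t > 0$
  \[
    Q e^{tE} = \sum_r t^{-(w + r)/2} (P_r e^{tE} + e^{tE} P_r'),
    \qquad
    Q e^{tF} = \sum_r t^{(w - r)/2} (R_r e^{tF} + e^{tF} R_r').
  \]
\end{Lem}

\begin{Lem}
  \label{lem:co}
  For each $k \geq 0$ there is a monic polynomial $b$, with coefficients in $\ZZ$, such that $b(\Box)$ belongs to the right ideal $U_{\geq k} U$.
\end{Lem}

\subsection{Holomorphic nilpotent elements}

Let $T_K$ be a maximal torus of $K$ with $W \in \gr{t}_K$. Let $\Phi \subset \gr{t}_K$ be the set of weights $\alpha$ of $\gr{p}_\C$ with $\langle \alpha, W \rangle > 0$, and put
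\[
  \CC \dfn \{ \xi \in \gr{t}_K \ ; \ \langle \xi, \sigma \alpha \rangle > 0 \text{ for all $\alpha \in \Phi$ and all $\sigma$ in the Weyl group of $K$} \}.
\]
The following is also proved in the appendix.

\begin{Lem}
  \label{lem:cone}
  If $\CC \neq \emptyset$ then $E$ is holomorphic, $\CC$ is the set of positive elements of $\gr{t}_K$, and $\CC + \Phi \subset \CC$.
\end{Lem}

We will use Harish-Chandra's holomorphic discrete series (\cite{hc}, \cite[Chapter~VI]{knapp}). Let $G_1$ be a product of Hermitian simple groups, with maximal compact subgroup $K_1$. Let $\tau$ be an irreducible representation of $K_1$ whose weights satisfy $\langle \xi, \alpha^\vee \rangle \geq N$ for all roots $\alpha$ of $\gr{p}^+$. If $N$ is large, there is an irreducible unitary representation $\pi_\tau$ of $G_1$ with $K_1$-types $S(\gr{p}^+) \otimes \tau$, in which $\gr{p}^- \dfn \overline{\gr{p}^+}$ annihilates $\tau$. For a unit vector $z \in \tau$, Harish-Chandra's decomposition of $g \in G_1$ gives
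\begin{equation}
  \label{eq:coefficient}
  | ( \pi_\tau(g) z, z ) | \leq \prod_j (\cosh r_j)^{-N},
\end{equation}
where the $r_j$ are the coordinates of the Cartan projection of $g$ along a maximal set of strongly orthogonal roots.

In any unitary representation in which $h$ is bounded from below, we have
\begin{equation}
  \label{eq:positiveE}
  -iE = \lim_{t \to +\infty} e^{-2t} \Ad(e^{tH}) h \geq 0.
\end{equation}

\begin{Lem}
  \label{lem:linearform}
  On a Hermitian simple ideal of $\gr{g}$ there is a real linear form that does not vanish at any holomorphic nilpotent element.
\end{Lem}
\begin{proof}
  Fix one $\pi_\tau$ and $z$, and take $Y \mapsto (-iYz, z)$. If $E$ is holomorphic, for either of the two complex structures, then $h$ is semibounded in $\pi_\tau$. So $-iE$ is semidefinite, as in~\eqref{eq:positiveE}. Thus $(Ez, z) = 0$ would give $Ez = 0$, contradicting~\eqref{eq:coefficient}.
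\end{proof}

\section{A priori estimates}
\label{sec:estimates}

\begin{Lem}
  \label{lem:hardy}
  For $j \in \{ \frac14, \frac54, \frac94, \ldots \}$ and $u \in \cinfty(\Omega)$ we have $\| |D|^j u \| \leq 6 \| |D|^{j + 1} E u \|$.
\end{Lem}
\begin{proof}
  Put $c \dfn 2j + 1$. By~\eqref{eq:casimir} and~\eqref{eq:homog}, $4 |D|^j F E u = (\Box - (H + c)^2) |D|^j u$. The joint spectrum of $\Box$ and $H$ consists of points $(\nu^2, it)$ with $t \in \R$ and $\nu \in i \R \cup [0, 1] \cup \N$. There $|\nu^2 - (it + c)^2| \geq |c - \re \nu| \, (c + \re \nu) \geq 3/4$.
\end{proof}

\begin{Prop}
  \label{prop:known}
  Let $X = X_h + X_e + X_n$ be the decomposition of $X \in \gr{g}$ into commuting hyperbolic, elliptic and nilpotent parts. If $X_h \neq 0$, or if $X = E$ is nilpotent and non-zero, then $X$ is bounded below on $\cinfty_0(\Omega)$. In the second case, for each $Q \in U(\gr{g}_E)$ there are finitely many $Q_i \in U(\gr{g}_E)$ with
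  \begin{equation}
    \label{eq:untwisted}
    \| Q u \| \leq \sum_i \| Q_i E u \|, \quad \forall u \in \cinfty_0(\Omega).
  \end{equation}
\end{Prop}
\begin{proof}
  Suppose $X_h \neq 0$, and let $[X_h + X_e, Q] = a Q$. Then
  \[
    |\re a| \, \| Q u \| \leq \| (X - a) Q u \| \leq \| Q X u \| + \| [X_n, Q] u \|.
  \]
  If $\re a \neq 0$, induction on the least $l$ with $(\ad X_n)^l Q = 0$ bounds $\| Q u \|$ by a norm of $Xu$. If $\re a = 0$, apply~\eqref{eq:gap} to $Qu$, using a triple whose nilpotent elements are eigenvectors of $\ad X_h$ with non-zero eigenvalues. This reduces matters to the previous case.

  Now let $X = E$. By Lemma~\ref{lem:hardy} for $l \geq 1$, and then by~\eqref{eq:gap} for $l = 0$, each $\| F^l u \|$ is bounded by finitely many norms $\| F^{l'} E u \|$. The algebra $U(\gr{s})$ is spanned by the elements $\Ad(e^{tE})(F^l) \Box^k$, and both $e^{tE}$ and $\Box$ commute with $E$. So for $P \in U(\gr{s})$ there are $P_i \in U(\gr{s})$ with $\| P u \| \leq \sum_i \| P_i E u \|$. For any $Q \in U$ it follows that
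  \[
    \| P Q u \| \leq \sum_i \left( \| P_i Q E u \| + \| P_i [E, Q] u \| \right).
  \]
  We conclude by induction on the least $l$ with $(\ad E)^l Q = 0$, for all $P$ at once.
\end{proof}

The next estimate is the source of all the uniformity in $\lambda$. It pairs the forward and the backward solution formulas for the twisted equation.

\begin{Prop}
  \label{prop:twisted}
  Let $R \in U_{\geq k} U$ commute with $E$, and let $Q \in U_{\geq 3 - k}$. There are $C, s$ such that
  \[
    \| Q R u \| \leq C \| (E + i \lambda) u \|_s, \quad \forall u \in \cinfty(\Omega), \ \forall \lambda \in \R.
  \]
\end{Prop}
\begin{proof}
  For smooth $g$ and $t, t' \geq 0$ set
  \[
    \Psi_g(t, t') \dfn e^{i \lambda (t + t')} ( Q R e^{tE} g, Q R e^{-t' E} g ).
  \]
  We have $Q R e^{tE} = e^{tE} \Ad(e^{-tE})(Q) R$, and $\Ad(e^{-tE})(Q) R$ is a polynomial in $t$ whose $l$-th coefficient lies in $U_{\geq 3 + 2l} U$. Moving an element of $U_w$ across $e^{(t + t')E}$ also raises the weight by $2$ for each power of $t + t'$. Therefore, apart from the phase, $\Psi_g$ is a finite sum of terms
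  \[
    t^{l} t'^{l'} ( S e^{(t + t') E} B g, B' g ),
    \quad S \in U_{\geq 6 + 2l + 2l'}, \quad B, B' \in U.
  \]
  By the first identity of Lemma~\ref{lem:transversal}, $|\Psi_g(t, t')| \leq C (1 + t + t')^{-3} \| g \|_s^2$, with $C, s$ independent of $\lambda$. If $f \dfn (E + i \lambda) u$ then $\partial_t \partial_{t'} \Psi_u = - \Psi_f$, hence
  \[
    \| Q R u \|^2 = \Psi_u(0, 0) = - \int_0^\infty \!\! \int_0^\infty \Psi_f(t, t') \, \dd t \, \dd t' \leq C \| f \|_s^2. \qedhere
  \]
\end{proof}

\begin{Cor}
  \label{cor:loss}
  For an integer $r \geq 0$ and $Q \in U_{\geq 3 - 2r}$ there are $C, s$ such that
  \[
    \| Q u \| \leq C (1 + |\lambda|^{-r}) \| (E + i \lambda) u \|_s, \quad \forall u \in \cinfty(\Omega), \ \forall \lambda \in \R \setminus \{0\}.
  \]
\end{Cor}
\begin{proof}
  Write $(-i \lambda)^r u = E^r u - \sum_{l < r} (-i \lambda)^{r - 1 - l} E^l (E + i \lambda) u$, and apply the proposition to $Q E^r$, with $R = 1$ and $k = 0$.
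\end{proof}

\section{A module of asymptotic vectors}
\label{sec:module}

Fix a sequence $\varepsilon_n \to 0$ in $(0, 1)$ and a non-principal ultrafilter on $\N$, to which the words \emph{almost all} refer. The \emph{order} of a sequence $a = (a_n)$ of complex numbers is the limit along the ultrafilter
\[
  \ord a \dfn \lim \frac{\log |a_n|}{\log \varepsilon_n} \in [-\infty, +\infty].
\]
The sequences of order $\geq 0$, modulo those of order $> 0$, form an algebraically closed field $\KK$, the residue field of Robinson's asymptotic numbers~\cite{lr}. The real sequences give an ordered subfield $\KK_\R$. Elements of $\C \subset \KK$ are called \emph{standard}, and all constants $C$ below are standard. An integer sequence whose absolute value is bounded by a standard number is a standard integer.

For a sequence $v = (v_n)$ in $\cinfty_0(\Omega)$, the inequality $\| v \|_s \leq \| v \|^{1 - 1/l} \| v \|_{ls}^{1/l}$ shows that
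\begin{equation}
  \label{eq:interpolation}
  \inf_s \ord \| v \|_s > - \infty
  \quad \Longrightarrow \quad
  \ord \| v \|_s = \ord \| v \| \text{ for all } s \geq 0.
\end{equation}

\begin{Def}
  We denote by $\MM$ the space of sequences in $\cinfty_0(\Omega)$ with $\ord \| v \|_s \geq 0$ for all $s$, modulo those among them with $\ord \| v \| > 0$.
\end{Def}

By~\eqref{eq:interpolation}, $U$ acts on the $\KK$-vector space $\MM$. The inner product induces a positive definite Hermitian form with values in $\KK$, for which $Q^*$ is adjoint to $Q$. We record three properties.
\begin{enumerate}
\item[(M1)] Non-zero nilpotent elements of $\gr{g}$, and non-zero elements of $\gr{p}$, act injectively on $\MM$. This follows from Proposition~\ref{prop:known}.
\item[(M2)] An eigenvalue of $\Box$ on a vector of parity $p$ is represented by a sequence in the right-hand side of~\eqref{eq:spectrum}. This follows from the Spectral Theorem.
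\item[(M3)] Given a torus in $K$ and a sequence of sets of weights, the corresponding projections act on $\MM$. Every $v \neq 0$ has a non-zero projection onto a single weight $\xi = (\xi_n)$, and then $\ord |\xi| \geq 0$. Indeed, the components $v_\xi$ satisfy $\| v \|^2 \leq C \| v \|_s \max_\xi \| v_\xi \|$ for large $s$, and $|\xi| \| v_\xi \| \leq C \| v \|_1$.
\end{enumerate}

\begin{Prop}
  \label{prop:integral}
  Suppose $\gr{g}_E \neq \gr{s}$. If $v \in \MM$ is non-zero, has parity $p$, and satisfies $\Box v = \nu^2 v$ with $\nu \in \KK$, then $\nu$ is represented by integers congruent to $p + 1$ modulo $2$.
\end{Prop}
\begin{proof}
  Assume otherwise, and let $\NN \dfn \KK U v$. Let $V \subset U$ be an irreducible $\ad \gr{s}$-submodule of highest weight $w$. The vectors in $Vv$ have parity $p + w$ modulo $2$, and by Kostant's theorem on tensor products~\cite{kostant} they are annihilated by
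  \begin{equation}
    \label{eq:kostant}
    \prod_{j = -w, -w + 2, \ldots, w} \left( \Box - (\nu + j)^2 \right).
  \end{equation}
  Being symmetric, $\Box$ is thus diagonalizable on $\NN$. By our assumption and (M2), each eigenvalue $(\nu + j)^2$ that occurs is at most $1$, so $|\re \nu + j| \leq 1$. Hence $\Box$ satisfies on $\NN$ a monic polynomial equation, of degree $d$, say.

  Let $Y \in \gr{g}$ be nilpotent. The annihilator of $\NN$ is a two-sided ideal, so $e^{t \ad Y} \Box$ satisfies the same equation for all $t \in \R$. This is a polynomial in $t$ whose coefficients are symmetric operators on $\NN$. If it had positive degree, its leading coefficient $q \neq 0$ would satisfy $q^d = 0$, which is impossible. Since nilpotent elements span $\gr{g}$, we conclude that $\Box$ commutes with $\gr{g}$ on $\NN$. Thus $\Box = \nu^2$ on $\NN$.

  Suppose $0 \neq Y \in \gr{g}_w$ with $w$ odd. Then $Yv \neq 0$ by (M1), so~\eqref{eq:kostant} gives $\nu^2 = (\nu + j)^2$ for an odd $j$. Hence $\nu \in \frac12 + \Z$. This contradicts (M2), since one of $v, Yv$ has parity $1$. So all the weights of $\gr{g}$ are even.

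  Let $w$ be the largest one. Each $Y \in \gr{g}_w$ commutes with $E$, so on $\NN$
  \begin{equation}
    \label{eq:adsquare}
    0 = (\ad Y)^2 \Box = 2 w^2 Y^2 + 4 [Y, [Y, F]] E.
  \end{equation}
  If $w \geq 4$ then $[Y, [Y, F]] \in \gr{g}_{2w - 2} = 0$, contradicting (M1). So $w = 2$ and $\gr{g}_2$ is Abelian. Define a commutative product on $\gr{g}_2$, with unit $E$, by $Y \circ Y' \dfn -\frac12 [Y, [Y', F]]$. Polarizing~\eqref{eq:adsquare} gives $Y Y' = (Y \circ Y') E$ on $\NN$. By (M1), the product is then associative and has no zero divisors, so $\gr{g}_2$ is isomorphic to $\R$ or $\C$.

  In the first case $\gr{g}$ is the sum of $\gr{s}$ and its centralizer, that is, $\gr{g}_E = \gr{s}$. In the second there is $Y$ with $Y \circ Y = -E$, whence $\| Y v \|^2 + \| E v \|^2 = 0$. Both are contradictions.
\end{proof}

\begin{Prop}
  \label{prop:positive}
  Let $x \in \MM$ be non-zero, with $h x = m x$ for a standard integer $m$, and $e_-^l x = 0$ for some $l \in \N$. Then the projection of $x$ onto the weights of $T_K$ outside $\CC$ is zero. In particular, $E$ is holomorphic.
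\end{Prop}
\begin{proof}
  Call a non-zero vector with these properties a vector of \emph{level} $m$. If $x' = e_-^j x \neq 0$ and $e_- x' = 0$, then $\| e_+ x' \|^2 = (m - 2j) \| x' \|^2$. So levels are non-negative.

  As $\ad e_-$ is locally nilpotent on $U$, an eigenvector $Q$ of $\ad h$ with eigenvalue $k$ maps $x$ to zero or to a vector of level $m + k$. Hence $Qx = 0$ if $k < -m$. The span of such $Q$ has a basis of weight vectors for $T_K$, so it also annihilates every projection of $x$ onto a set of weights. In particular a non-zero projection has level $m$. By (M3), it suffices to treat $x$ of a single weight $\xi$, and to show that $\xi_n \in \CC$ for almost all $n$. We use induction on $m$, and distinguish three cases.

  First, suppose that a root $\kappa$ of $K$ satisfies $\langle \kappa, W \rangle > 0$ and $r \dfn \langle \xi, \kappa^\vee \rangle > 0$. Let $y_\pm$ be standard root vectors for $\pm \kappa$, with $y_+^* = y_-$. Since $y_-$ lowers the level, there is a largest $j$ with $x' \dfn y_-^j x \neq 0$, and $j \geq 1$ because $\| y_- x \|^2 \geq r \| x \|^2$. We have $(y_+^j x', x) \neq 0$. So, with $k \dfn 2j - r$,
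  \[
    0 < \| y_+^a x' \|^2 = a! \, k (k - 1) \cdots (k - a + 1) \| x' \|^2,
    \quad 1 \leq a \leq j.
  \]
  Thus $k \geq j$, that is, $r \leq j$. So $r$ is standard and $y_-^r x \neq 0$. This vector has a lower level, and its weight is the reflection of $\xi$ in $\kappa$. We conclude by induction, since $\CC$ is invariant under the Weyl group.

  Second, suppose that $\bar{Y} x \neq 0$ for some $Y \in \gr{p}_\C$ of weight $\alpha \in \Phi$. By induction $\xi_n - \alpha \in \CC$ for almost all $n$, and Lemma~\ref{lem:cone} applies.

  In the remaining case, take $0 \neq Y \in \gr{p}_\C$ of weight $\alpha \in \Phi$. Then $Yx = (Y + \bar{Y}) x \neq 0$ by (M1). With $B$ the Killing form, which is positive on $\gr{p}$,
  \[
    0 < \| Y x \|^2 = ([Y, \bar{Y}] x, x) = B(Y, \bar{Y}) \langle \xi, \alpha \rangle \| x \|^2.
  \]
  So $\langle \xi_n, \alpha \rangle > 0$ for all $\alpha \in \Phi$ and almost all $n$. As the first case is excluded, $W$ and $-\xi_n$ lie in a common closed Weyl chamber. Given $\alpha \in \Phi$, let $\alpha'$ be its conjugate in that chamber. On the orbit of $\alpha$, the point $\alpha'$ maximizes $\langle \cdot, W \rangle$, so $\alpha' \in \Phi$. It also minimizes $\langle \xi_n, \cdot \rangle$. Therefore $\xi_n \in \CC$.
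\end{proof}

\section{Rescaling}
\label{sec:rescaling}

In this section $u = (u_n)$ is a sequence of smooth functions, each lying in some irreducible subspace of $L^2_0(\Omega)$.

\begin{Def}
  The sequence $u$ is \emph{admissible} if $\ord \| (E + i \varepsilon) u \|_s \geq 0$ for every $s$. It is \emph{singular} if, in addition, $\inf_s \ord \| u \|_s = - \infty$.
\end{Def}

\begin{Lem}
  \label{lem:singular}
  Suppose that $\| (E + i \lambda_n) u_n \|_n \leq 1$ and $\| u_n \|_{s_0} \to \infty$, with $\lambda_n \in \R$. Then $\lambda_n \to 0$ and $\lambda_n \neq 0$ for large $n$. After conjugating the $u_n$ for which $\lambda_n < 0$, the sequence $u$ is singular for $\varepsilon_n \dfn |\lambda_n|$.
\end{Lem}
\begin{proof}
  The claims on $\lambda_n$ follow from Corollary~\ref{cor:loss} and Proposition~\ref{prop:known}. Put $f \dfn (E + i \varepsilon) u$. Applying Proposition~\ref{prop:known} $l$ times to $Eu = f - i \varepsilon u$, we get $\| u \|_{s_0} \leq C \| f \|_s + C \varepsilon^l \| u \|_s$ for some $s$. Hence $\ord \| u \|_s \leq -l$.
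\end{proof}

Let $u$ be admissible, $f \dfn (E + i \varepsilon) u$, and $\tilde{u} \dfn e^{\frac12 (\log \varepsilon) H} u$. Then
\[
  (E + i) \tilde{u} = \varepsilon^{-1} \tilde{f},
  \qquad
  \| |D|^j \tilde{u} \| = \varepsilon^j \| |D|^j u \|,
  \qquad
  \| Q \tilde{u} \| = \varepsilon^{-w/2} \| Q u \| \text{ for } Q \in U_w.
\]
Together with Corollary~\ref{cor:loss}, this gives
\begin{gather}
  \label{eq:minus2}
  \ord \| Q u \| \geq -2 \text{ for } Q \in U_{\geq 0},
  \qquad
  \ord \| Q \tilde{u} \| \geq -2 \text{ for } Q \in U_{\leq 0}, \\
  \label{eq:error}
  \ord \| |D|^j (E + i) \tilde{u} \| \geq j - 1.
\end{gather}
What matters in~\eqref{eq:minus2} is that the bound does not depend on $Q$. For real $j \geq 0$ define
\[
  \beta_j(u) \dfn \ord \| |D|^j \tilde{u} \|, \qquad \beta(u) \dfn \sup_j \beta_j(u).
\]
The function $j \mapsto \beta_j(u)$ is concave by H\"older's inequality, and at least $-2$. So it is non-decreasing.

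\begin{Lem}
  \label{lem:dichotomy}
  Let $u$ be admissible. Either $\beta(u) = \infty$ and $u$ is not singular, or $\beta_j(u) = \beta(u) < \infty$ for all large $j$.
\end{Lem}
\begin{proof}
  Lemma~\ref{lem:hardy} and~\eqref{eq:error} give $\beta_j \geq \min \{ \beta_{j + 1}, j \}$ for $j = \frac14, \frac54, \ldots$ If $\beta_j < j$ for one such $j$, then $\beta_j = \beta_{j + 1}$, and by concavity the function is constant from $j$ on.

  Otherwise $\beta(u) = \infty$, and $\ord \| F^l u \| \geq 0$ for all $l \geq 1$. Fix $Q \in U$ and $\delta > 0$, and let $t \dfn \varepsilon^\delta$. Expanding $(1 - e^{tF})^l$, we have
  \[
    (Q u, u) = \left( (1 - e^{tF})^l u, Q^* u \right) - \sum_{k = 1}^l (-1)^k \binom{l}{k} ( Q e^{ktF} u, u ).
  \]
  The first term is at most $t^l \| F^l u \| \| Q^* u \|$ in absolute value. It has order $\geq 0$ for large $l$, since $\ord \| Q^* u \| > -\infty$. By the second identity of Lemma~\ref{lem:transversal} and~\eqref{eq:minus2}, the other terms have order $\geq -4 - c \delta$, where $c$ depends only on $Q$. Letting $\delta \to 0$ we get $\ord (Qu, u) \geq -4$ for every $Q$. So $\ord \| u \|_s \geq -2$ for every $s$.
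\end{proof}

\begin{Prop}
  \label{prop:limit}
  Let $u$ be singular. There are $\mu \in \KK_\R$, bounded from above by a standard number, and a non-zero $v \in \MM$ with $\Box v = \mu v$, such that each $v_n$ lies in the closed $\SL_2(\R)$-invariant subspace generated by $u_n$. If $\mu \geq 0$, then moreover
  \begin{equation}
    \label{eq:hbounds}
    \| h v \|^2 \leq C \| v \|^2, \qquad (h v, v) \geq C^{-1} \| v \|^2.
  \end{equation}
\end{Prop}
\begin{proof}
  \emph{Step 1: an eigenvalue.} By Lemma~\ref{lem:dichotomy}, $\beta(u) < \infty$. Each $z \in \ZZ$ acts on $u_n$ by a scalar $z_n$. Since $z^l u$ is admissible, $l \ord (z_n) + \beta_0(u) \geq -2$ for all $l$, so $\ord (z_n) \geq 0$.

  Take a positive integer $j > \beta(u)$, and $b$ as in Lemma~\ref{lem:co} with $k = 2j + 3$. Proposition~\ref{prop:twisted} with $Q = F^j$ gives $\beta(b(\Box) u) \geq j > \beta(u)$. Now $b(\Box) u = (\Box - \mu_1) \cdots (\Box - \mu_d) u$, where the $\mu_r$ are sequences of order $\geq 0$, and all the partial products are admissible. One of the factors must increase $\beta$. Replacing $u$ by a partial product, we obtain an admissible $u$ and a sequence $\mu$ of order $\geq 0$ such that
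  \[
    \beta \dfn \beta(u) < \beta((\Box - \mu) u).
  \]
  Put $y \dfn \varepsilon^{-\beta} \tilde{u}$. By Lemma~\ref{lem:dichotomy} and~\eqref{eq:error}, there is $j_0 > 0$ such that for all $j \geq j_0$
  \begin{equation}
    \label{eq:y}
    \ord \| |D|^j y \| = 0, \quad
    \ord \| |D|^j (\Box - \mu) y \| > 0, \quad
    \ord \| |D|^j (E + i) y \| > 0.
  \end{equation}
  Since $\Box$ is symmetric and commutes with $|D|^j$, the imaginary part of $\mu$ has positive order. We may therefore take $\mu$ real.

  \emph{Step 2: moments.} Let $j \geq j_0$, $c \dfn 2j + 1$ and $\zeta \dfn D_\pm^j y$. By~\eqref{eq:casimir}, \eqref{eq:homog} and~\eqref{eq:y},
  \[
    (H + c)^2 \zeta = (\mu + 4 D) \zeta
  \]
  up to an error whose norm has positive order. In particular $\| H \zeta \| \leq \| (H + c)^2 \zeta \|$ has order $\geq 0$. Pair this equation with $H \zeta$ and with $\zeta$, take real parts, and use $[H, D] = -2D$. We obtain, in $\KK_\R$,
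  \begin{equation}
    \label{eq:moments}
    c \| H \zeta \|^2 = 2 (D \zeta, \zeta),
    \qquad
    (c^2 - \mu) \| \zeta \|^2 = \| H \zeta \|^2 + 4 (D \zeta, \zeta).
  \end{equation}
  For the minus sign, the first identity forces $\| D_-^{j + 1/2} y \|^2 = 0$ in $\KK$. Hence $p_j \dfn \| D_+^j y \|^2$ is non-zero in $\KK$ for $j \geq j_0 + \frac12$. For the plus sign we get
  \[
    (c^2 - \mu) p_j = (4 + 2/c) \, p_{j + 1/2}.
  \]
  Taking $j = j_0 + \frac12$ shows that $\mu < (2 j_0 + 2)^2$.

  From now on $j \dfn j_0 + 1$, $\zeta \dfn D_+^j y$ and $\rho \dfn 1 + |\mu|$. The ratios $p_{j + 1/2} / p_j$ and $p_{j + 1} / p_{j + 1/2}$ lie between $\rho / C$ and $C \rho$. By Chebyshev's inequality, after enlarging $C$, at least half of the spectral measure of $D$ for the vector $D_+^{j + 1/2} y$ is carried by $[\rho / C, C \rho]$. Choose a smooth $\phi \geq 0$, compactly supported in $(0, \infty)$ and equal to $1$ on $[1/C, C]$. Set
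  \[
    v \dfn \phi(D / \rho) y.
  \]
  Then $\| v \|^2$ is comparable to $\rho^{-2j} p_j$, so $\ord \| v \| = 0$.

  \emph{Step 3: regularity.} Writing $\phi(D / \rho)$ as a Fourier integral of the $e^{tF}$, we see that $v_n$ is smooth and that, for $Q \in U$,
  \begin{equation}
    \label{eq:commute}
    Q v = \sum_{l} \frac{(-1)^l}{l! \, \rho^l} \, \phi^{(l)}(D / \rho) \left( (\ad D)^l Q \right) y,
  \end{equation}
  a finite sum. The norm of each term is at most $C \| F^r ((\ad D)^l Q) y \|$, for any fixed $r$. For large $r$ we have $F^r (\ad D)^l Q \in U_{\leq 0}$, so $\ord \| Q v \| \geq - 2 - \beta$ by~\eqref{eq:minus2}. By~\eqref{eq:interpolation}, $v$ defines a non-zero element of $\MM$, and $\Box v = \mu v$ by~\eqref{eq:y}. The same holds for $v' \dfn D^{-1} \phi(D / \rho) y$.

  \emph{Step 4: the case $\mu \geq 0$.} Here $\rho \leq C$. So $\| D v \|^2 \leq C \| v \|^2$ and $(D v, v) \geq C^{-1} \| v \|^2$. By~\eqref{eq:commute} with $Q = E$, together with~\eqref{eq:y} and~\eqref{eq:moments},
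  \[
    \| E v \|^2 \leq C ( \| \zeta \|^2 + \| H \zeta \|^2 ) \leq C' \| v \|^2.
  \]
  Finally, $v = D v'$ and $(H + 1) D = D (H - 1)$, so~\eqref{eq:casimir} gives
  \[
    4 (-i E v, v) = (4 F E D v', v') = \mu (D v', v') + \left( D (H - 1) v', (H - 1) v' \right) \geq 0,
  \]
  because $v'$ and $H v'$ lie in the positive spectral subspace of $D$. Since $h = -iE + D$, this proves~\eqref{eq:hbounds}.
\end{proof}

\section{Globally solvable structures}
\label{sec:solvable}

Let $\gr{h}_0 \oplus \R(E + A)$ be almost bounded; we allow $\gr{h}_0 = 0$ and $A = 0$. Put $\gr{c} \dfn [\gr{h}_0, \gr{h}_0]$. Let $T_0 \subset T$ be the smallest torus whose Lie algebra $\gr{t}_0$ contains $A$ and the center of $\gr{h}_0$. Both $\gr{c}$ and $T_0$ commute with $\gr{s}$. A smooth function is \emph{pure} if it lies in an irreducible subspace of $L^2_0(\Omega)$, is annihilated by $\gr{c}$, and is an eigenvector of $T_0$ and of $e^{\pi W}$.

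\begin{Prop}
  \label{prop:key}
  Let $u$ be a singular sequence of pure functions, with weights $\chi_n \in \gr{t}_0$. Then $E$ is holomorphic. Moreover, there are integers $N, m \geq 1$ and $\eta_n \in \widehat{T}$, with $\ord |\eta| \geq 0$, such that for almost all $n$: $\eta_n$ is positive, $\langle \eta_n, W \rangle = m$, and the projection of $\eta_n$ onto $\gr{t}_0$ is $N \chi_n$.
\end{Prop}
\begin{proof}
  Take $v$ and $\mu$ from Proposition~\ref{prop:limit}. The $v_n$ are pure, of weight $\chi_n$, and almost all have the same parity $p$. By (M3), $\ord |\chi| \geq 0$.

  If $\gr{g}_E = \gr{s}$, then $E$ is holomorphic, and $\eta$ is positive exactly when $\langle \eta, W \rangle > 0$. As $W \notin \gr{t}_0$, the restriction map $\widehat{T} \to \widehat{T}_0 \times \Z$, whose last entry is $\langle \cdot, W \rangle$, has finite cokernel. So for a fixed $N$ we can lift $N (\chi_n, 1)$ by a linear map, and we are done.

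  Suppose $\gr{g}_E \neq \gr{s}$. By Proposition~\ref{prop:integral} and the upper bound on $\mu$, we have $\mu = \nu^2$ for a standard integer $\nu \geq 0$ with $\nu \equiv p + 1$. Let $v^{(m)}$ be the component of $v$ on which $h = m$. By~\eqref{eq:hbounds},
  \[
    \sum_{1 \leq m \leq 2C^2} m \| v^{(m)} \|^2 \geq (hv, v) - \frac{\| h v \|^2}{2 C^2} \geq \frac{\| v \|^2}{2C}.
  \]
  So $v^{(m)} \neq 0$ for a standard $m \geq 1$, and $m \equiv p$. By~\eqref{eq:casimir}, a vector $x$ with $\Box x = \nu^2 x$ and $hx = kx$ satisfies $4 \| e_- x \|^2 = ((k - 1)^2 - \nu^2) \| x \|^2$. Hence $m \geq \nu + 1$, and $e_-^{(m - \nu + 1)/2} v^{(m)} = 0$.

  Apply Proposition~\ref{prop:positive} to $v^{(m)}$, with $T_K \supset T$. It shows that $E$ is holomorphic. By (M3), $v^{(m)}$ has a non-zero component $x$ of a single weight $\eta$ for $T$. All the claims hold with $N = 1$, except perhaps positivity.

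  Define $\omega_n \in \gr{k}$ by $\langle \omega_n, Y \rangle \| x_n \|^2 = (-iY x_n, x_n)$ for $Y \in \gr{k}$. The line $\C x_n$ is invariant under $\gr{c} + \gr{t}$, so $\omega_n$ commutes with $\gr{c} + \gr{t}$. By maximality of $T$ we have $\omega_n \in \gr{t}$, and so $\omega_n = \eta_n$. Decomposing $x$ under $T_K$, we get for each root $\alpha$ of $\gr{p}^+$
  \[
    \langle \eta, \alpha \rangle \| x \|^2 = \sum_\xi \langle \xi, \alpha \rangle \| x_\xi \|^2.
  \]
  By Proposition~\ref{prop:positive}, the weights outside $\CC$ contribute zero in $\KK$. For the weights in $\CC$, the numbers $\langle \xi, \alpha \rangle$ are positive (Lemma~\ref{lem:cone}) and lie in a fixed discrete subgroup of $\R$. Thus $\langle \eta, \alpha \rangle > 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main3}: the estimate]
  Suppose the estimate fails for $s = s_0$. Take $\gr{h}_0 = 0$ and $A = 0$. By orthogonality it then fails on pure functions, so there are pure $u_n$ as in Lemma~\ref{lem:singular}. By Proposition~\ref{prop:key}, $E$ is holomorphic.
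\end{proof}

With two nilpotent directions no exception remains.

\begin{Prop}
  \label{prop:plane}
  Let $\gr{n} \subset \gr{g}$ be an Abelian subalgebra consisting of nilpotent elements, with basis $E_1, E_2$. The operators
  \[
    P_\lambda \dfn (E_1 + i \lambda(E_1), E_2 + i \lambda(E_2)), \quad \lambda \in \gr{n}^*,
  \]
  are bounded below on $\cinfty_0(\Omega)$, uniformly in $\lambda$.
\end{Prop}
\begin{proof}
  By the estimate just proved, we may assume that all non-zero elements of $\gr{n}$ are holomorphic. So are then their non-zero components in the simple ideals. By Lemma~\ref{lem:linearform}, no projection of $\gr{n}$ to a simple ideal is injective.

  Proposition~\ref{prop:known} and Corollary~\ref{cor:loss} cover $\lambda = 0$ and $|\lambda| \geq 1$. By compactness, it remains to treat $0 < |\lambda| < 1$ with $\lambda / |\lambda|$ close to a given unit vector $\lambda_0$. Let $E$ span $\ker \lambda_0$, and fix $P \in U$ commuting with $\gr{g}_E$.

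  For a simple ideal $\gr{g}' \subset \gr{g}_E$, take $0 \neq E' \in \gr{n}$ with no component in $\gr{g}'$. It is not proportional to $E$, so $|\lambda(E')| \geq |\lambda| / C$. Also $U(\gr{g}')$ has weight zero for a triple containing $E'$. By Corollary~\ref{cor:loss} there is $r$, \emph{independent of} $Q \in U(\gr{g}')$, such that
  \[
    \| Q P u \| \leq C |\lambda|^{-r} \| P_\lambda u \|_s,
  \]
  where $C, s$ depend on $Q$. The Laplacians of the simple ideals commute, so the same holds for all $Q \in U(\gr{g}_E)$.

  Now $E P u = P (E + i \lambda(E)) u - i \lambda(E) P u$. Applying~\eqref{eq:untwisted} $r$ times to $Pu$, we get
  \[
    \| Q P u \| \leq C \| P_\lambda u \|_s + C |\lambda|^r \sum_i \| Q_i P u \| \leq C' \| P_\lambda u \|_{s'},
  \]
  where $Q_i \in U(\gr{g}_E)$. The products $QP$ span $U$, so the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}: necessity]
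  Suppose that $\dd'$ does not have closed range. By Proposition~\ref{prop:known}, no element of $\gr{h}$ has a non-zero hyperbolic part, and $\gr{h}$ contains no non-zero nilpotent element. The ideal $[\gr{h}, \operatorname{rad} \gr{h}]$ consists of nilpotent elements, and a non-compact semisimple algebra contains non-zero ones. Hence $\gr{h} = \gr{c} \oplus \gr{z}$, with $\gr{c}$ compact semisimple and $\gr{z}$ central.

  The elliptic and nilpotent parts depend linearly on $X \in \gr{z}$. They form subspaces $\gr{z}_e$ and $\gr{z}_n$ whose sum is Abelian and commutes with $\gr{h}$. If $\dim \gr{z}_n \geq 2$, we decompose functions under the closure of $\exp \gr{z}_e$, and Proposition~\ref{prop:plane} shows that $\dd'$ is bounded below. So $\dim \gr{z}_n \leq 1$, and $\gr{h}$ is bounded or almost bounded.

  In both cases $\dd'$ is bounded below on the functions orthogonal to the $\gr{c}$-invariant ones, because the non-zero eigenvalues of the Casimir operator of $\gr{c}$ stay away from $0$. So the estimate fails on $\gr{c}$-invariant functions.

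  Let $\gr{h}$ be bounded. For a $\gr{c}$-invariant $u$ of weight $\eta \in \widehat{T}$, the norm $\| \dd' u \|_s$ is comparable to $|\eta|_{\gr{h}} \| u \|_s$, and $|\eta| \| u \|_s \leq C \| u \|_{s + 1}$. If (a) were false, there would be $l$ with $|\eta|_{\gr{h}} > (2 + |\eta|)^{-l}$ whenever $|\eta|_{\gr{h}} \neq 0$, and the range would be closed.

  Let $\gr{h}$ be almost bounded. By orthogonality, there are $s_0$ and pure $u_n$ with $\| \dd' u_n \|_n \leq 1$ and $\| u_n \|_{s_0} \to \infty$; we compute $\dd'$ in a basis of $\gr{h}$ containing $E + A$. On $u_n$ we have $E + A = E + i \langle \chi_n, A \rangle$. By Lemma~\ref{lem:singular} we may assume that $u$ is singular, with $\varepsilon_n = \langle \chi_n, A \rangle$. Since $|\chi_n|_{\gr{h}_0} \| u_n \|_s$ is bounded for each $s$, we get $\ord |\chi|_{\gr{h}_0} = \infty$. Proposition~\ref{prop:key} shows that $E$ is holomorphic, and gives positive $\eta_n$ with $\langle \eta_n, W \rangle = m$ and
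  \[
    \ord \langle \eta, A \rangle = 1, \qquad \ord (2 + |\eta|) = 0, \qquad \ord |\eta|_{\gr{h}_0} = \infty.
  \]
  So the inequalities~\eqref{eq:liouville}, with any fixed exponent, hold for almost all $n$. A subsequence satisfies (b).
\end{proof}

\section{Non-solvable structures}
\label{sec:nonsolvable}

We first produce automorphic forms of prescribed weight by means of Poincar\'e series. When $\gr{h}$ is bounded we put $\gr{p}^\pm = 0$, so that every $\eta$ is positive.

\begin{Lem}
  \label{lem:poincare}
  Let $\gr{h}$ be bounded, or almost bounded with $E$ holomorphic. There is $N \in \N$ such that for every positive $\eta \in \widehat{T}$ there is a non-zero $x \in \cinfty(\Omega)$ with
  \[
    \gr{p}^- x = 0,
    \qquad
    Y x = i N \langle \eta, Y \rangle x \text{ for } Y \in \gr{h}_0 + \gr{t},
    \qquad
    \| x \|_s \leq C_s (1 + |\eta|)^{C_s} \| x \|,
  \]
  where the $C_s$ do not depend on $\eta$.
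\end{Lem}
\begin{proof}
  It suffices to work on the adjoint group and pull back. So let $G = G_E \times G'$, where $G_E$ has Lie algebra $\gr{g}_E$, and write $\eta = \eta_E + \eta'$ accordingly. Conjugating $\Gamma$, we may assume that $\Gamma \cap K = \{1\}$.

  Let $L'$ be the projection to $G'$ of the compact connected group with Lie algebra $\gr{h}_0 + \gr{t}$. The element $\eta'$ is central in its Lie algebra. The Killing form is rational on the weight lattice of a maximal torus of $K$. So, for $N$ sufficiently divisible and independent of $\eta$, $N \eta'$ defines a character $\chi'$ of $L'$, and $N \eta_E$ is an extreme weight of an irreducible representation $\tau$ of $K \cap G_E$. Let $z \in \tau$ be a unit vector of that weight. The centralizer of $\eta_E$ in $\gr{k} \cap \gr{g}_E$ acts on $z$ by $i N \langle \eta_E, \cdot \rangle$. Since $\eta$ is positive, all the weights of $\tau$ satisfy $\langle \xi, \alpha^\vee \rangle \geq N / C$ for the roots $\alpha$ of $\gr{p}^+$.

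  Fix a bump function $0 \leq \psi \leq 1 = \psi(0)$, with small support, on a complement of the Lie algebra of $L'$ in that of $G'$. Put $\phi'(\exp(Y) l) \dfn \psi(Y) \chi'(l)$ for $l \in L'$, extend by zero, and define
  \[
    \phi(g_E, g') \dfn (\pi_\tau(g_E) z, z) \, \phi'(g'),
    \qquad
    x(\Gamma g) \dfn \sum_{\gamma \in \Gamma} \phi(\gamma g).
  \]
  The number of lattice points in a ball grows at most exponentially with the radius. So by~\eqref{eq:coefficient}, for large $N$ the series converges locally uniformly, with a bound independent of $\eta$. If $\gamma \neq 1$ and $\phi(\gamma) \neq 0$, then $\gamma_E$ stays at a definite distance from $K \cap G_E$. Enlarging $N$, we get $|x(\Gamma) - 1| \leq 1/2$ for all $\eta$.

  The two differential equations hold for $\phi$, hence for $x$. Since $\gr{p}^- z = 0$, $x$ is an eigenfunction of the Laplacian of $G_E$ with eigenvalue $O(1 + |\eta|^2)$. Its derivatives of order $s$ along $G'$ are $O((1 + |\eta|)^s)$. So $x$ is smooth and $\| x \|_s \leq C_s (1 + |\eta|)^s$. Finally, for large $s$, the Sobolev inequality gives $1 \leq C \| x \|_s^2 \leq C \| x \| \| x \|_{2s}$. This bounds $\| x \|^{-1}$ by a power of $2 + |\eta|$.
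\end{proof}

Suppose now that $E$ is holomorphic. Then $e_- \in \gr{p}^-$, so $x$ is a non-constant lowest weight vector for $\gr{s}$, of weight $k \dfn N \langle \eta, W \rangle$. By~\eqref{eq:gap}, $k \geq 1$. Thus $x$ generates a copy of the unitary representation $\mathcal{D}_k$ of $\SL_2(\R)$ of lowest weight $k$.

By~\eqref{eq:positiveE}, for $\lambda > 0$ the equation $(E + i \lambda) u = x$ has a solution $u \in \mathcal{D}_k$. We can write $u = \theta(-iE) x$, where $\theta$ is smooth, $\theta(t) = -i / (t + \lambda)$ for $t \geq 0$, and $\theta(t) = 0$ for $t \leq -\lambda / 2$. The Fourier transform of $\theta$ is integrable against every polynomial, and $\Ad(e^{tE})$ is polynomial in $t$. Hence $u \in \cinfty_0(\Omega)$.

Realize $\mathcal{D}_k$ on holomorphic functions in the unit disc, with $x / \| x \|$ corresponding to the constant $1$. Evaluation at the boundary point fixed by $e^{tE}$ is a continuous functional $\ell$ on the smooth vectors, and $\ell \circ E = 0$. So $i \lambda \ell(u) = \ell(x) = \| x \|$. This gives $s_0$ and $C$, depending on $k$ but not otherwise on $x$ or $\lambda$, with
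\begin{equation}
  \label{eq:blowup}
  \| u \|_{s_0} \geq \frac{\| x \|}{C \lambda}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main3}: the converse]
  Let $E$ be holomorphic, and take $\gr{h}_0 = 0$, $A = 0$. The positive elements form a non-empty open cone in $\gr{t}$, so we can fix a positive $\eta \in \widehat{T}$. Let $\lambda \to 0$ in~\eqref{eq:blowup}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}: sufficiency]
  Let $x_n$ be given by Lemma~\ref{lem:poincare} for $\eta_n$, with $\| x_n \| = 1$. In case (a), $x_n$ is orthogonal to the kernel of $\dd'$, and $\| \dd' x_n \|_s \leq C |\eta_n|_{\gr{h}} \| x_n \|_s \to 0$ for every $s$. So the range is not closed.

  In case (b), $k = N \langle \eta_n, W \rangle$ takes finitely many values. Put $\lambda_n \dfn N \langle \eta_n, A \rangle$, and solve $(E + i \lambda_n) u_n = \lambda_n x_n$ as above. By~\eqref{eq:blowup}, $\| u_n \|_{s_0} \geq 1/C$. Since $A$ and $\gr{h}_0$ commute with $\gr{s}$,
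  \[
    (E + A) u_n = \lambda_n x_n,
    \qquad
    Y u_n = i N \langle \eta_n, Y \rangle u_n \text{ for } Y \in \gr{h}_0.
  \]
  By Corollary~\ref{cor:loss}, each norm $\| u_n \|_s$ is bounded by fixed powers of $1 / \lambda_n$ and $2 + |\eta_n|$. Then~\eqref{eq:liouville} gives $\dd' u_n \to 0$ in every Sobolev norm. So the range is not closed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
  Clearly (1) implies (2). Assume (3); we must exclude (b). Without a Hermitian factor no nilpotent element is holomorphic. If $\rank K \leq 2$, then $\dim T_0 \leq 1$ because $W \notin \gr{t}_0$. The numbers $\langle \eta, A \rangle$ then form a discrete group, and~\eqref{eq:liouville} is impossible. So (3) implies (1).

  Assume that (3) fails. In a Hermitian factor, choose a root $\alpha$ that is a vertex of the weight polytope of $\gr{p}^+$, and a triple for which $e_+$ is a root vector for $\alpha$. Then $W$ is a positive multiple of $\alpha$, and $E$ is holomorphic. With $T$ a maximal torus of $K$, the hyperplane $\alpha^\perp \subset \gr{t}$ commutes with $\gr{s}$.

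  The positive elements of $\gr{t}$ form an open rational polyhedral cone. The root $\alpha$ spans an extreme ray of the dual cone, so $\alpha^\perp$ contains a facet, of dimension $\rank K - 1 \geq 2$. Take linearly independent $\xi_1, \xi_2 \in \widehat{T}$ in that facet, and a positive $\eta_0 \in \widehat{T}$. The weights $\eta = \eta_0 + p \xi_1 + q \xi_2$, with $p, q \in \N$, are positive and have the same $\langle \eta, W \rangle$. Let
  \[
    O \dfn \{ A \in \alpha^\perp \ ; \ \langle \xi_1, A \rangle > 0 > \langle \xi_2, A \rangle \}.
  \]
  Given $A \in O$, we can let $p, q \to \infty$ with $\langle \eta, A \rangle$ bounded, so the union of the hyperplanes $\eta^\perp$ is dense in $O$. Hence, for each $n$, the set of $A \in O$ such that $0 < \langle \eta, A \rangle < (2 + |\eta|)^{-n}$ for some such $\eta$ is open and dense. By Baire's theorem some $A$ lies in all of these sets. The flow of $E + A$ is ergodic, and it is not stable by Theorem~\ref{main1}. So (2) fails.
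\end{proof}

\begin{Rem}
  \label{rem:degree2}
  Let $G = \SL_2(\R)^3$, and write~\eqref{eq:example} as $X = E + A$, with $a$ a Liouville number. The structure defined by $\gr{h} = \R E \oplus \R A$ is solvable in degree one by Proposition~\ref{prop:known}, but not in degree two. Indeed, take $x_n$ and $\lambda_n$ as in the proof of sufficiency for $\R X$. Then $x_n = A x_n / (i \lambda_n)$ lies in the range of $(u, u') \mapsto E u + A u'$. If $E u + A u' = x_n$, projecting onto the copy of $\mathcal{D}_k$ generated by $x_n$ and applying $\ell$ gives $\| u' \|_{s_0} \geq 1 / (C \lambda_n)$. Since $\lambda_n x_n \to 0$ in $\cinfty(\Omega)$, this range is not closed.
\end{Rem}

\appendix

\section{Proofs of the algebraic lemmas}
\label{ap}

\begin{proof}[Proof of Lemma~\ref{lem:transversal}]
  The element $e^{-F} e^{E} e^{-F}$ represents the non-trivial element of the Weyl group of $\gr{s}$, so it maps $U_{\leq 0}$ onto $U_{\geq 0}$. Since $\Ad(e^{F})$ preserves $U_{\leq 0}$,
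  \[
    U_{\leq 0} + \Ad(e^E) U_{\leq 0} = \Ad(e^F) (U_{\leq 0} + U_{\geq 0}) = U.
  \]
  Write $Q = \sum_r (P_r + \Ad(e^E) P_r')$, with $P_r, P_r' \in U_{-r}$. Apply $\Ad(e^{\frac12 (\log t) H})$, which multiplies $U_w$ by $t^{w/2}$, and compose on the right with $e^{tE}$. This gives the first identity. The second is the first for the triple $(F, -H, E)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:co}]
  The Harish-Chandra homomorphism $U_0 \to U(\gr{g}_0)$ has kernel contained in $U_{\geq 1} U$. It maps $\ZZ$ into the center of $U(\gr{g}_0)$, which is a finitely generated module over the image. As $H$ lies in that center, there is a monic polynomial $p$ over $\ZZ$ with $p(H) \in U_{\geq 1} U$.

  For $Q \in U_j$ we have $p(H - j) Q = Q p(H) \in U_{\geq j + 1} U$. So $p(H - j)$ maps $U_{\geq j} U$ into $U_{\geq j + 1} U$. Hence left multiplication by $H$ on $U / U_{\geq k} U$ is integral over $\ZZ$.

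  The right ideals $I_j \dfn E^j U + U_{\geq k} U$ decrease from $I_0 = U$ to $I_k = U_{\geq k} U$, and are preserved by left multiplication by $H$ and $\Box$. By~\eqref{eq:casimir},
  \[
    \Box E^j = E^j \Box \equiv (H - 2j - 1)^2 E^j \pmod{E^{j + 1} U}.
  \]
  Thus $\Box$ acts on $I_j / I_{j + 1}$ as a polynomial in $H$, and satisfies there a monic equation over $\ZZ$. Let $b$ be the product of these $k$ polynomials.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cone}]
  The cone $\CC$ is convex and invariant under the Weyl group, so it contains an element $\xi_0$ of the center of $\gr{k}$. Every simple ideal of $\gr{g}_E$ contributes to $\Phi$, since $e_+$ has a non-zero component in it. So $\xi_0$ has a non-zero component in each of these ideals, and they are Hermitian. The positive eigenspace $\gr{p}^+$ of $-i \ad \xi_0$ in $(\gr{p} \cap \gr{g}_E)_\C$ defines an invariant complex structure, and its roots include $\Phi$. A root $\alpha$ of $\gr{p}^+$ with $\langle \alpha, W \rangle < 0$ would have $-\alpha \in \Phi$, which is impossible. So $E$ is holomorphic.

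  In each simple ideal, $\gr{p}^+$ is irreducible under $K$, and the maximum of $\langle \cdot, W \rangle$ on its weight polytope is attained at a vertex. Hence every vertex is conjugate to an element of $\Phi$. So $\CC$ is defined by $\langle \xi, \alpha \rangle > 0$ for all roots $\alpha$ of $\gr{p}^+$, which is positivity. Finally, $\gr{p}^+$ is Abelian, so $\langle \alpha, \alpha' \rangle \geq 0$ for any two of its roots. This gives $\CC + \Phi \subset \CC$.
\end{proof}

\end{document}
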